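\documentclass[reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks[1]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}[section]
\numberwithin{equation}{section}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bH}{\mathbb H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\gS}{\mathfrak S}
\newcommand{\gn}{\mathfrak n}
\newcommand{\sC}{\mathsf C}
\newcommand{\sD}{\mathsf D}
\newcommand{\sB}{\mathsf B}
\newcommand{\sK}{\mathsf K}
\newcommand{\sw}{\mathsf w}
\newcommand{\rmq}{\mathrm q}
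\newcommand{\rmc}{\mathrm c}
\newcommand{\free}{\mathrm{free}}
\newcommand{\one}{\mathbf 1}
\newcommand{\tG}{\widetilde\Gamma}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\wick}[1]{{:}\,#1\,{:}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}

\title{$\Phi^4_d$ limits of Bose gases with short-range interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the $\Phi^4_2$ measure from a dilute Bose gas on the two-dimensional torus. At inverse temperature $\lambda\to0$, the pair potential may be any even nonnegative function of range at most $\lambda^\eta$, $\eta>1/2$, whose rescaled scattering energy is of order one. Hard discs are included. We prove convergence of the relative free energy and Hilbert--Schmidt convergence of all fixed-order reduced density matrices, with polynomial rates. For scaled smooth potentials of range $\varepsilon=\lambda^\eta$, these limits hold for every $\eta>0$; they were known for $\eta<1/2$. In three dimensions, we extend the derivation of the $\Phi^4_3$ correlations from $\eta<1/26$ to $\eta<1/4$. In this range, the quantum and Hartree free energies differ by an explicit term of order $\lambda^{1/2}\varepsilon^{-3}$, and they agree in the limit exactly when $\eta<1/6$.
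\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $\Lambda=(\R/2\pi\Z)^d$ with $d\in\{2,3\}$. The complex $\Phi^4_d$ measure with coupling $g>0$ is the renormalized version of the formal expression
$$
\dd\nu(\Phi)\propto\exp\Big[-\int_\Lambda\Big(|\nabla\Phi|^2+m_0|\Phi|^2+\frac g2|\Phi|^4\Big)\Big]\,\mathrm D\Phi .
$$
This paper concerns its derivation from the Gibbs state $\Gamma_\lambda=Z_\lambda^{-1}e^{-\bH_\lambda}$ of a grand-canonical Bose gas. On the $n$-particle sector,
$$
\bH_\lambda=\lambda\sum_{j=1}^n(-\Delta_{x_j}-\vartheta)+\lambda^2\sum_{i<j}w(x_i-x_j)+\mathrm{const}.
$$
The inverse temperature $\lambda$ and the range $\varepsilon$ of $w$ both tend to zero, and the chemical potential $\vartheta$ supplies the mass counterterm. With $z$ the classical partition function and $\gamma_\nu^{(k)}$ the correlation operators, the limits of interest are
$$
\boxed{\ \log\frac{Z_\lambda}{Z_\free}-\log z\longrightarrow0,\qquad
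\big\|k!\lambda^k\Gamma_\lambda^{(k)}-\gamma_\nu^{(k)}\big\|_{\gS^2}\longrightarrow0\quad(k\geq1).\ }
$$
In three dimensions, $z$ refers to the Hartree measure with the same potential $w$.

The derivation of nonlinear Gibbs measures started with \cite{LNR15}, and fixed potentials in dimensions two and three were treated in \cite{LNR21,FKSS22}. Fr\"ohlich, Knowles, Schlein and Sohinger \cite{FKSS25} first reached $\Phi^4_2$, for ranges that shrink more slowly than any power of $\lambda$. Nam, R.~Zhu and X.~Zhu \cite{NZZ25} reached $\Phi^4_3$ for $\varepsilon=\lambda^\eta$ with small $\eta>0$. Jougla and Rougerie \cite{JR26} obtained the two-dimensional free energy for $\eta<1/24$. Trapped gases and general polynomials are considered in \cite{CKRT26,NYZ26}. The best ranges known to us are those of Liang \cite{Lia26}, namely $\eta<1/2$ for $d=2$ and $\eta<1/26$ for $d=3$. The latter exponent was not optimized there.

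Up to a logarithm, the mean distance between particles is $\lambda^{1/2}$. In all of these results, each particle therefore interacts with a diverging number of others. The dilute regime $\eta>1/2$ is stated as an open problem in \cite[Section~1]{JR26}.

We solve this problem in two dimensions. Theorem~\ref{thm:dilute} requires no regularity, radial symmetry or positive definiteness of $w$, and no lower bound on its range. The potential enters the limit only through its scattering energy, which determines $g$. In particular, hard discs of diameter $e^{-4\pi/(g\lambda)}$ give the $\Phi^4_2$ measure with coupling $g$. For the smooth potentials of \cite{Lia26}, Theorem~\ref{thm:all} covers every $\eta>0$.

In three dimensions, Theorem~\ref{thm:three} treats the model of \cite{NZZ25,Lia26} for $\eta<1/4$. The reduced density matrices converge throughout this range. The free-energy limit holds for $\eta<1/6$ and fails for $1/6\leq\eta<1/4$, where we identify the missing term. We do not reach the dilute regime in three dimensions, and we do not claim that $1/4$ is optimal.

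Our starting point is Liang's upper-symbol framework \cite{Cub26,Lia26}, in which the Golden--Thompson inequality leads to a Poisson process with random intensity. Such processes also describe the mean-field gas in \cite{DNR26}. For singular potentials, we first soften the interaction at the expense of kinetic energy. This idea is due to Dyson \cite{Dys57}; see \cite{LY01} for two dimensions, \cite{LSS05} for the use of high momenta only, and \cite{NRT21} for nonradial potentials. It was applied at positive temperature in \cite{Sei08,DMS20}. The expansion in \cite{DMS20,MS20} determines the interaction free energy of the two-dimensional dilute gas to leading order. Here the interaction energy diverges, and we need an absolute error $o(1)$. We obtain it from a Poisson concentration inequality \cite{Wu00} and a Jastrow-type factor that differs from one only on an extremely small set.

In three dimensions, we compute the conditional means of the energy differences that are estimated in absolute value in \cite{Lia26}. Their fluctuations then contribute only at second order. To control that contribution, we prove a local density bound for the Hartree measure. The passage from the Hartree measure to $\Phi^4_3$ is quoted from \cite{NZZ25,Lia26}.

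\subsection{Organization of the paper}
Section~\ref{sec:setup} states the results, and Section~\ref{sec:strategy} sets up the probability space and outlines the proofs. Section~\ref{sec:fluct} estimates the conditional fluctuations. The free energies are treated in Sections~\ref{sec:two} and~\ref{sec:three}, and the density matrices in Section~\ref{sec:rdm}. Section~\ref{sec:local} deduces the remaining local limits. The three-dimensional correction is evaluated in Appendix~\ref{app}.

\section{Setup and results}\label{sec:setup}

Throughout, $\lambda$ is sufficiently small and $L=\log(1/\lambda)$. The constants $c,C>0$, and those implicit in $\lesssim$, depend only on the fixed data of the theorem being proved. We write $O(\lambda^\infty)$ for a quantity that is $O(\lambda^j)$ for every $j$. Unmarked norms are $L^2$ norms of functions and operator norms of operators.

\subsection{Classical field theory}
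Let $h=1-\Delta$ on $L^2(\Lambda)$, and let $\mu_0$ be the circular complex Gaussian measure with covariance $\sC_0=h^{-1}$, whose kernel is $G(x-y)$. For a field $\Phi$ with law $\mu_0$, put $M_\rmc=\wick{|\Phi|^2}$. Wick ordering always refers to the covariance of the field concerned. The correlation operators of a measure $\nu$ are defined as forms by $\gamma_\nu^{(k)}=\int|\Phi^{\otimes k}\rangle\langle\Phi^{\otimes k}|\dd\nu$. For $d=2$, $g>0$ and $m\in\R$, set
$$
X_{g,m}=\int_\Lambda\Big(\frac g2\wick{|\Phi|^4}+m\,\wick{|\Phi|^2}\Big),\qquad
z_{g,m}=\int e^{-X_{g,m}}\dd\mu_0,\qquad
\dd\nu_{g,m}=z_{g,m}^{-1}e^{-X_{g,m}}\dd\mu_0 .
$$
The measure derived in \cite{Lia26} is $\nu_{1,0}$.

\subsection{Many-body framework}
On the bosonic Fock space over $L^2(\Lambda)$, let $\cN$ be the number operator, $\bH_0=\lambda\,\mathrm d\Gamma(h)$, and $\Gamma_\free=Z_\free^{-1}e^{-\bH_0}$. A state $\Gamma=\bigoplus_n\Gamma_n$ has reduced density matrices $\Gamma^{(k)}=\sum_{n\geq k}\binom nk\tr_{k+1,\dots,n}\Gamma_n$. We use the operators
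$$
\sC_\lambda=\lambda(e^{\lambda h}-1)^{-1}=\lambda\Gamma_\free^{(1)},\qquad \sD=\sC_0-\sC_\lambda,
$$
with kernels $G_\lambda(x-y)$ and $D(x-y)$. The rescaled free density $\varrho=G_\lambda(0)$ is of order $L$ for $d=2$ and of order $\lambda^{-1/2}$ for $d=3$. Since $0\leq t^{-1}-(e^t-1)^{-1}\leq\min\{1/2,t^{-1}\}$,
\begin{equation}\label{eq:D}
0\leq\sD\leq\lambda/2,\qquad\|\sD\|_{\gS^2}^2\lesssim\lambda^{2-d/2}\lesssim\lambda\varrho .
\end{equation}

A particle configuration $\mathbf x=(x_j)$ has centered density $M_\rmq=\lambda\sum_j\delta_{x_j}-\varrho$. Given a profile $v$, let $w_\varepsilon$ be the periodization of $\varepsilon^{-d}v(\cdot/\varepsilon)$, and let $\sw$ be convolution with $w_\varepsilon$. Its symbol is $\widehat v(\varepsilon k)$, where $\widehat v(\xi)=\int v(x)e^{-i\xi\cdot x}\dd x$. The quantum and classical Hartree interactions are
\begin{equation}\label{eq:W}
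W_\diamond=\tfrac12\ip{M_\diamond}{\sw M_\diamond}-\alpha_\diamond\ip1{M_\diamond}-\beta_\diamond,\qquad\diamond\in\{\rmq,\rmc\},
\end{equation}
with real counterterms specified below. We regard $W_\rmq$ as a multiplication operator on Fock space. In each model, $Z_\lambda=\tr e^{-\bH_\lambda}$ and $\Gamma_\lambda=Z_\lambda^{-1}e^{-\bH_\lambda}$.

\subsection{Two-dimensional model}

\begin{assumption}\label{ass:dilute}
The potential $w:\R^2\to[0,\infty]$, which may depend on $\lambda$, is measurable and even, and vanishes for $|x|>\lambda^\eta$.
\end{assumption}

Let $B_r$ be the ball of radius $r$ about the origin. The effective coupling is
\begin{equation}\label{eq:g}
g_\lambda(w)=\frac2\lambda\min\Big\{\int_{B_1}\Big(|\nabla\varphi|^2+\frac\lambda2w\varphi^2\Big):\ 1-\varphi\in H^1_0(B_1;\R)\Big\}.
\end{equation}
For radial $w$, it equals $4\pi/(\lambda\log(1/\mathfrak a))$, where $\mathfrak a$ is the scattering length of $\lambda w$ \cite{LY01}. With $g=g_\lambda(w)$, we take
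\begin{equation}\label{eq:H}
\bH_\lambda=\bH_0+\lambda^2\sum_{i<j}w(x_i-x_j)+\mathbb A,\qquad
\mathbb A=(m-2g\varrho)\lambda\cN+|\Lambda|(g\varrho^2-m\varrho).
\end{equation}
This operator is defined by its closed quadratic form. If $w$ has a hard core, $e^{-\bH_\lambda}$ is zero on the orthogonal complement of the form domain.

\begin{theorem}[Dilute limit in two dimensions]\label{thm:dilute}
Fix $\eta>1/2$ and a compact set $\mathcal K\subset(0,\infty)\times\R$. There is $c>0$ such that the following holds, uniformly over all $w$ satisfying Assumption~\ref{ass:dilute} and all $m$ with $(g,m)\in\mathcal K$, where $g=g_\lambda(w)$. For every fixed $k\geq1$, the Gibbs state of \eqref{eq:H} satisfies
\begin{equation}\label{eq:main2}
\Big|\log\frac{Z_\lambda}{Z_\free}-\log z_{g,m}\Big|\lesssim\lambda^c,\qquad
\big\|k!\lambda^k\Gamma_\lambda^{(k)}-\gamma^{(k)}_{\nu_{g,m}}\big\|_{\gS^2}\lesssim_k\lambda^c .
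\end{equation}
\end{theorem}

We next consider the profiles of \cite{Lia26}.

\begin{assumption}\label{ass:smooth}
The profile $v\in C_c^\infty(\R^2)$ is even and nonnegative, with $\widehat v\geq0$ and $\widehat v(0)=1$.
\end{assumption}

We compute the counterterms from the covariance of the free quantum gas:
\begin{equation}\label{eq:ct2}
\alpha_\rmq=\int w_\varepsilon G_\lambda+\frac\lambda2w_\varepsilon(0),\qquad
\beta_\rmq=\frac{|\Lambda|}2\Big(\int w_\varepsilon G_\lambda^2+\lambda\varrho\,w_\varepsilon(0)\Big).
\end{equation}

\begin{theorem}[All exponents in two dimensions]\label{thm:all}
Let $v$ satisfy Assumption~\ref{ass:smooth}, and let $\varepsilon=\lambda^\eta$ with any fixed $\eta>0$. Then the Gibbs state of $\bH_\lambda=\bH_0+W_\rmq$, with the counterterms \eqref{eq:ct2}, satisfies \eqref{eq:main2} with $(g,m)=(1,0)$ and some $c>0$.
\end{theorem}

\begin{remark}
For $\eta<1/2$, the counterterms \eqref{eq:ct2} differ by $O(\lambda^{1-2\eta}L)$ from those of \cite{Lia26}, which are $\int w_\varepsilon G$ and $\frac{|\Lambda|}2\int w_\varepsilon G^2$. This follows from \eqref{eq:D} and \cite[Lemma~A.2]{Lia26}. The terms containing $w_\varepsilon(0)$ remove the self-interaction in \eqref{eq:W}, which is no longer small when $\eta\geq1/2$.
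\end{remark}

\begin{corollary}[Exponentially small ranges]\label{cor:exp}
Fix $g_*,t>0$ and $m\in\R$, and consider the Hamiltonian \eqref{eq:H}. For hard discs of diameter $e^{-4\pi/(g_*\lambda)}$, the bounds \eqref{eq:main2} hold with the limiting parameters $(g_*,m)$. For $w=w_\varepsilon$, with $v$ as in Assumption~\ref{ass:smooth} and $\varepsilon=e^{-t/\lambda}$, they hold with the limiting parameters $((1+t/4\pi)^{-1},m)$.
\end{corollary}

\subsection{Three-dimensional model}
We use the assumptions of \cite{NZZ25,Lia26}.

\begin{assumption}\label{ass:three}
The profile $v\in L^1(\R^3)$ is nonnegative and $\widehat v(0)=1$. For some $\delta_0>0$,
$$
0\leq\widehat v(\xi)\lesssim(1+|\xi|)^{-3-\delta_0},\qquad|\nabla^j\widehat v(\xi)|\lesssim(1+|\xi|)^{-j},\quad j=1,2 .
$$
\end{assumption}

In particular, $v$ is continuous and $v(0)>0$. Fix $m\in\R$. In \eqref{eq:W}, take $\beta_\rmq=\beta_\rmc=0$ and
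\begin{equation}\label{eq:ct3}
\begin{gathered}
\alpha_\rmc=\int w_\varepsilon G-\frac1{(2\pi)^6}\sum_{n,j\in\Z^3}\frac{\widehat v(\varepsilon n)^2+\widehat v(\varepsilon n)\widehat v(\varepsilon j)}{h(n)h(j)h(n+j)}-m+1,\\
\alpha_\rmq=\alpha_\rmc+O(\lambda^{1/2}+\lambda\varepsilon^{-3}).
\end{gathered}
\end{equation}
Any such $\alpha_\rmq$ is allowed. This includes the choice in \cite[Theorem~2.4]{Lia26}, as shown in the proof of that theorem. The Hartree measure is $\dd\nu_\varepsilon=z_\varepsilon^{-1}e^{-W_\rmc}\dd\mu_0$. We also set
\begin{equation}\label{eq:s}
s_\rmc=\frac{|\Lambda|}2\int w_\varepsilon(G^2-G_\lambda^2),\qquad s_\rmq=\frac{|\Lambda|}2\lambda\varrho\,w_\varepsilon(0).
\end{equation}

\begin{theorem}[Quantum-to-Hartree limit in three dimensions]\label{thm:three}
Let $v$ satisfy Assumption~\ref{ass:three}, let $\varepsilon=\lambda^\eta$ with $0<\eta<1/4$, and put $\delta=L^2\lambda^{1/2}\varepsilon^{-2}$. For every fixed $k\geq1$, the Gibbs state of $\bH_\lambda=\bH_0+W_\rmq$ satisfies
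\begin{equation}\label{eq:main3}
\Big|\log\frac{Z_\lambda}{Z_\free}-\log z_\varepsilon-(s_\rmc-s_\rmq)\Big|\lesssim\delta,\qquad
\big\|k!\lambda^k\Gamma_\lambda^{(k)}-\gamma_{\nu_\varepsilon}^{(k)}\big\|_{\gS^2}\lesssim_k\delta^{1/4}.
\end{equation}
Moreover, with $\zeta$ the Riemann zeta function,
\begin{equation}\label{eq:zeta}
s_\rmc-s_\rmq=\Big(\frac{\pi^{3/2}}2|\zeta(1/2)|\,v(0)+o(1)\Big)\lambda^{1/2}\varepsilon^{-3}.
\end{equation}
Within this range, $\log(Z_\lambda/Z_\free)-\log z_\varepsilon$ therefore tends to zero if and only if $\eta<1/6$.
\end{theorem}

\begin{corollary}[Derivation of $\Phi^4_3$]\label{cor:three}
Let $\nu_{\Phi^4_3}$ be the limit of $\nu_\varepsilon$ identified in \cite[Theorem~2.6]{NZZ25}. Under the assumptions of Theorem~\ref{thm:three}, $k!\lambda^k\Gamma_\lambda^{(k)}\to\gamma^{(k)}_{\nu_{\Phi^4_3}}$ in $\gS^2$ for every fixed $k\geq1$.
\end{corollary}

\section{Proof strategy}\label{sec:strategy}

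We work on the probability space of \cite[Section~3]{Lia26}. Let $u,u'$ be independent Gaussian fields with covariances $\sC_\lambda,\sD$. Then $u$ is smooth and $\Phi=u+u'$ has law $\mu_0$. Given $(u,u')$, let $\mathbf x$ be a Poisson process with intensity $|u|^2/\lambda$. Let $\xi$ be the normalized coherent vector with parameter $u/\sqrt\lambda$. Then
\begin{equation}\label{eq:upper}
\Gamma_\free=\E|\xi\rangle\langle\xi|,\qquad\ip\xi{X\xi}=\E[X(\mathbf x)\mid u]
\end{equation}
for multiplication operators $X$. For a weight $F$, write
$$
\tG_F=\E\big[F|\xi\rangle\langle\xi|\big],\qquad
\gamma_F^{(k)}[u]=\E\big[F|u^{\otimes k}\rangle\langle u^{\otimes k}|\big]=k!\lambda^k\tG_F^{(k)},
$$
and define $\gamma_F^{(k)}[\Phi]$ in the same way. Our trial weights are invariant under phase rotations, so the trial states commute with $\cN$.

Let $\cH$ denote relative entropy. If $F$ is a probability density depending on $(u,u')$, the Berezin--Lieb inequality \cite[Lemma~B.1]{Lia26} gives
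\begin{equation}\label{eq:BL}
\cH(\tG_F,\Gamma_\free)\leq\E[F\log F].
\end{equation}
For $\bH_\lambda=\bH_0+W_\rmq$, this and the Golden--Thompson inequality yield
\begin{equation}\label{eq:sandwich}
\cH(\tG_F,\Gamma_\lambda)-\E[F(\log F+W_\rmq)]\leq\log\frac{Z_\lambda}{Z_\free}\leq\log\E e^{-W_\rmq}.
\end{equation}

\subsection{Relative free energy}
For smooth potentials, we show that the two sides of \eqref{eq:sandwich} nearly agree for a suitable $F$. The main point is that $\log\E[e^{-W_\rmq}\mid u]$ is close to $-\E[W_\rmq\mid u]$. In the dilute case, both sides must first be modified. On the right, Dyson's lemma replaces $w$ by a bounded interaction between isolated pairs. On the left, we insert short-range correlations into $\tG_F$.

Three standard probabilistic estimates will be used. First, a Gaussian polynomial $X$ of degree at most four satisfies \cite[Chapter~5]{Jan97}
\begin{equation}\label{eq:chaos}
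\|X\|_{L^p}\lesssim p^2\|X\|_{L^1},\qquad p\geq1 .
\end{equation}
Second, let $\sigma$ be a centered Gaussian field on $\Lambda$ with $\E|\sigma(x)|^2\leq b$ and $\E|\sigma(x)-\sigma(y)|^2\lesssim b(|x-y|/\lambda)^c$. The inequalities of Dudley and Borell \cite{AT07} give
\begin{equation}\label{eq:sup}
\PP(\|\sigma\|_\infty^2>Cbp)\leq e^{-p},\qquad p\geq L .
\end{equation}
Third, let $X$ be a functional of a Poisson process with finite intensity measure $\rho$, and let $D_zX$ be its increment when a point $z$ is added. Wu's inequality \cite{Wu00} states that
$$
\operatorname{Ent}(e^X)\leq\E\Big[e^X\int\big(D_zX\,e^{D_zX}-e^{D_zX}+1\big)\dd\rho(z)\Big].
$$
We have $xe^x-e^x+1\leq x^2$ for $|x|\leq1$. Applying the inequality to $tX$ and integrating the derivative of $t^{-1}\log\E e^{tX}$ over $(0,1)$, we obtain
\begin{equation}\label{eq:Wu}
\log\E e^X\leq\E X+b^2\rho(\Lambda)\qquad\text{whenever }|D_zX|\leq b\leq1 .
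\end{equation}

\subsection{Reduced density matrices}
The free-energy bounds and Pinsker's inequality show that $\Gamma_\lambda$ is close to a trial state in trace norm. For $d=2$, the error is a power of $\lambda$, while the moments of $\lambda\cN$ grow only logarithmically, and this suffices. For $d=3$, we also use the kernel domination of \cite{Lia26}.

\section{Conditional fluctuation estimates}\label{sec:fluct}

In this section, $w=w_\varepsilon$ with $\lambda\leq\varepsilon\leq1$, and $v$ satisfies Assumption~\ref{ass:smooth} or~\ref{ass:three}. Thus $0\leq\sw\leq1$, $w(0)\lesssim\varepsilon^{-d}$, and $\|\sw^{1/2}\phi\|_\infty\leq w(0)^{1/2}\|\phi\|$. Put
$$
M=|u|^2-\varrho,\qquad R_\diamond=M_\diamond-M,\qquad y_\diamond=\sw^{1/2}(M-\alpha_\diamond),\qquad Y_\diamond=\sw^{1/2}R_\diamond .
$$
Given $u$, both $R_\rmq$ and $R_\rmc=2\re(\bar uu')+\wick{|u'|^2}$ are centered. For real $\phi$, the conditional variance of $\ip\phi{R_\diamond}$ is
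$$
q_\rmq(\phi)=\lambda\|\phi u\|^2,\qquad q_\rmc(\phi)=2\ip{\phi u}{\sD\phi u}+\tr(\phi\sD\phi\sD).
$$
Let $\sB_\diamond$ be the conditional covariance operator of $Y_\diamond$ on $L^2(\Lambda;\R)$. Completing the square gives
\begin{equation}\label{eq:square}
\begin{gathered}
W_\diamond=\tfrac12\|y_\diamond+Y_\diamond\|^2-\tfrac12|\Lambda|\alpha_\diamond^2-\beta_\diamond,\\
\Delta_\diamond:=W_\diamond-\E[W_\diamond\mid u]=\ip{y_\diamond}{Y_\diamond}+\tfrac12\big(\|Y_\diamond\|^2-\tr\sB_\diamond\big).
\end{gathered}
\end{equation}
Let $\sK_1$ be convolution with $wD$. By \eqref{eq:D} and $\widehat v\geq0$, we have $0\leq\sK_1\leq\lambda w(0)/2$. With the constants \eqref{eq:s},
\begin{equation}\label{eq:traces}
\begin{aligned}
\tfrac12\tr\sB_\rmq&=\tfrac\lambda2w(0)\|u\|^2=s_\rmq+\tfrac\lambda2w(0)\ip1M,\\
\tfrac12\tr\sB_\rmc&=\ip u{\sK_1u}+\tfrac{|\Lambda|}2\textstyle\int wD^2=s_\rmc+\wick{\ip u{\sK_1u}} .
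\end{aligned}
\end{equation}
Young's inequality gives $\tr(\phi\sD\phi\sD)\leq\|D\|^2\|\phi\|^2$. Hence, by \eqref{eq:D},
\begin{equation}\label{eq:n}
\|\sB_\diamond\|\lesssim\lambda\gn,\qquad\gn:=\varrho+\big\||u|\,\sw\,|u|\big\|\leq\varrho+\|w*|u|^2\|_\infty .
\end{equation}
The last step is Schur's test, which applies because $w\geq0$.

\begin{lemma}\label{lem:mgf}
If $\phi$ is real and $\lambda\|\phi\|_\infty\leq1$, then
$$
\E[e^{\ip\phi{R_\diamond}}\mid u]\leq e^{q_\diamond(\phi)},\qquad
\big|\E[e^{i\ip\phi{R_\diamond}}\mid u]\big|\leq e^{-\frac12(1-\lambda^2\|\phi\|_\infty^2)q_\diamond(\phi)} .
$$
\end{lemma}

\begin{proof}
Put $\mathsf T=\sD^{1/2}\phi\sD^{1/2}$ and $\psi=\sD^{1/2}\phi u$. Then $\|\mathsf T\|\leq\lambda\|\phi\|_\infty/2$ and $q_\rmc(\phi)=\tr\mathsf T^2+2\|\psi\|^2$. For $z\in\{1,i\}$, the logarithm of $\E[e^{z\ip\phi{R_\diamond}}\mid u]$ equals
$$
\frac1\lambda\int|u|^2(e^{z\lambda\phi}-1-z\lambda\phi)\quad\text{or}\quad-\tr[\log(1-z\mathsf T)+z\mathsf T]+z^2\ip\psi{(1-z\mathsf T)^{-1}\psi},
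$$
for $\diamond=\rmq$ and $\diamond=\rmc$, respectively. For $z=1$, use $e^x-1-x\leq x^2$ on $[-1,1]$ and $-\log(1-x)-x\leq x^2$ on $[-\frac12,\frac12]$. For $z=i$, take real parts and use $2(1-\cos x)\geq x^2-x^4$, $\log(1+x^2)\geq x^2-x^4$ and $(1+x^2)^{-1}\geq1-x^2$.
\end{proof}

\begin{lemma}\label{lem:fluct}
Let $A\geq L^2$, with $\lambda^2\varepsilon^{-d}A$ sufficiently small. On the event $\|y_\diamond\|^2+\tr\sB_\diamond\leq A$,
$$
0\leq\log\E[e^{-t\Delta_\diamond}\mid u]\lesssim\lambda\gn A+\lambda^2\varepsilon^{-d}A^2,\qquad t\in\{1,2\}.
$$
\end{lemma}

\begin{proof}
We omit $\diamond$. By Jensen's inequality, it suffices to prove the upper bound for $t=2$. Lemma~\ref{lem:mgf}, with $\phi=-4\sw^{1/2}y$, gives
$$
\E[e^{-4\ip yY}\mid u]\leq e^{16\|\sB\|A}.
$$
For the quadratic term, we use a Hubbard--Stratonovich transformation, as in \cite{FKSS22}. Let $\sigma$ be an independent real Gaussian field with covariance $4\sw$, so that $\E[e^{-2\|Y\|^2}\mid u]=\E[e^{i\ip\sigma R}\mid u]$. The decay of $\widehat v$ gives $w(0)-w(x)\lesssim\varepsilon^{-d}(|x|/\varepsilon)^c$. By \eqref{eq:sup}, we have $\lambda^2\|\sigma\|_\infty^2\leq\theta:=C\lambda^2\varepsilon^{-d}A\leq1$ outside an event of probability $e^{-3A}$. Apply the second bound of Lemma~\ref{lem:mgf} and integrate over $\sigma$:
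$$
\E[e^{-2\|Y\|^2}\mid u]\leq\det\big(1+4(1-\theta)\sB\big)^{-1/2}+e^{-3A}
\leq e^{-2\tr\sB}\big(e^{2\theta A+4\|\sB\|A}+e^{-A}\big).
$$
Here we used $\log(1+x)\geq x-x^2/2$. The claim follows from \eqref{eq:square}, the Cauchy--Schwarz inequality, \eqref{eq:n} and $e^{-A}\leq\lambda^2$.
\end{proof}

\section{Relative free energy in two dimensions}\label{sec:two}

We treat two cases together. The \emph{dilute case} is that of Theorem~\ref{thm:dilute}. The \emph{smooth case} is that of Theorem~\ref{thm:all} with $\eta\leq1/2$ and $(g,m)=(1,0)$. Write $X_0=X_{g,m}[\Phi]$ and $f=z_{g,m}^{-1}e^{-X_0}$.

\begin{proposition}\label{prop:two}
In both cases,
$$
\Big|\log\frac{Z_\lambda}{Z_\free}-\log z_{g,m}\Big|+\|\Gamma_\lambda-\tG_f\|_{\gS^1}\lesssim\lambda^c,\qquad\tr[(\lambda\cN)^k\Gamma_\lambda]\lesssim_kL^{2k}.
$$
\end{proposition}

\subsection{Classical estimates}
The conditional mean of $X_0$ is
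\begin{equation}\label{eq:Xl}
X_\lambda:=\E[X_0\mid u]=\frac g2\int|u|^4+\E[\mathbb A\mid u]\geq-CL^2 .
\end{equation}
The next two lemmas are forms of Nelson's argument; see \cite{Sim74}.

\begin{lemma}\label{lem:classical}
We have $z_{g,m}\geq1$, $\|e^{-X_0}\|_{L^p}\lesssim_p1$ for $p<\infty$, and
$$
\|X_0-X_\lambda\|_{L^2}+\|f-\E[f\mid u]\|_{L^2}\lesssim\lambda^{1/4}.
$$
The map $(g,m)\mapsto e^{-X_{g,m}}\in L^2(\mu_0)$ is locally Lipschitz. In the smooth case, $\|\E[W_\rmq\mid u]-X_0\|_{L^2}\lesssim\lambda^c$.
\end{lemma}

\begin{proof}
Jensen's inequality gives $z_{g,m}\geq1$. By the Hausdorff--Young inequality, $G$ and $G_\lambda$ are uniformly bounded in $L^6$. Wick's rule and \eqref{eq:D} then give
$$
\|X_0-X_\lambda\|_{L^2}^2=|\Lambda|\int\big[g^2(G^4-G_\lambda^4)+m^2(G^2-G_\lambda^2)\big]\lesssim\|D\|\lesssim\lambda^{1/2}.
$$
By \eqref{eq:chaos} and \eqref{eq:Xl}, $\PP(X_0<-CL^2-1)\leq\exp(-c\lambda^{-1/8})$. For fixed $(g,m)$, the law of $X_0$ does not depend on $\lambda$, so this bounds all moments of $e^{-X_0}$.

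Now use $|e^{-x}-e^{-y}|\leq|x-y|(e^{-x}+e^{-y})$, H\"older's inequality and \eqref{eq:chaos}. Applied to two values of $(g,m)$, they give the Lipschitz bound. Applied to $X_{g,m}[u+u']$ and $X_{g,m}[u+u'']$, with $u''$ an independent copy of $u'$, they bound $f-\E[f\mid u]$.

In the smooth case, \eqref{eq:ct2} and \eqref{eq:traces} give $\E[W_\rmq\mid u]=\int w_\varepsilon(y)X^y\dd y$, where
$$
X^y=\frac12\int\wick{|u(x)|^2|u(x+y)|^2}\dd x+G_\lambda(y)\re\int\wick{\overline{u(x)}\big(u(x+y)-u(x)\big)}\dd x .
$$
At $y=0$, this equals $X_\lambda$. Using $|e^{ik\cdot y}-1|^2\leq2|k||y|$, we obtain
$$
\|X^y-X_\lambda\|_{L^2}^2\lesssim|y|\sum_k|k|\Big[\Big(\sum_j\frac1{h(j)h(j+k)}\Big)^2+\frac{L^2}{h(k)^2}\Big]\lesssim L^2|y|,
$$
since the sum over $j$ is $O(h(k)^{-1}\log(2+|k|))$. Integration against $w_\varepsilon$ completes the proof.
\end{proof}

Let $\cG=\{\|u\|_\infty\leq L^3,\ \|\nabla u\|_\infty\leq\lambda^{-1/2}L^3\}$. We have $\E|u(x)|^2\lesssim L$ and $\E|\nabla^ju(x)|^2\lesssim\lambda^{-j}$ for $j=1,2$. Thus \eqref{eq:sup} gives $\PP(\cG^c)\leq2e^{-L^4}$.

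\begin{lemma}\label{lem:Nelson}
Let $X(\mathbf x)$ take values in $[-CL^3,\infty]$. Let $X'$ be a polynomial in $u$ of degree at most four, with $\|X'-X_0\|_{L^2}\lesssim\lambda^c$. If $\E[e^{-X}\mid u]\leq e^{-X'+C\lambda^c}$ on $\cG$, then $\E e^{-X}\leq z_{g,m}(1+C\lambda^{c/2})$.
\end{lemma}

\begin{proof}
Condition on $(u,u')$. The event $\cG\cap\{|X'-X_0|\leq\lambda^{c/2}\}$ contributes at most $e^{C\lambda^{c/2}}z_{g,m}$. By \eqref{eq:chaos}, its complement has probability at most $3e^{-L^4}$, and it contributes at most $3e^{CL^3-L^4}$.
\end{proof}

\subsection{A Dyson lemma}
In this subsection and the next two, we are in the dilute case. Consider parameters with
\begin{equation}\label{eq:param}
4\lambda^\eta\leq2r\leq s\leq K^{-1}\leq1,\qquad\lambda^{1/4}\leq\kappa\leq1/4 .
\end{equation}
Let $Q$ project onto the momenta $|p|>K$, and let $U_r=(\pi r^2)^{-1}\one_{B_r}$.

\begin{lemma}\label{lem:Dyson}
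If the points of $\mathcal Y\subset\Lambda$ have mutual distances at least $s$, then, as forms on $H^1(\Lambda)$,
$$
-\Delta Q+\frac\lambda2\sum_{y\in\mathcal Y}w(\cdot-y)\geq(1-2\kappa)\frac{g\lambda}2\sum_{y\in\mathcal Y}U_r(\cdot-y)-\frac{C\lambda}\kappa\Big(\frac{rK}s\Big)^2 .
$$
\end{lemma}

\begin{proof}
Weak compactness of the minimizers in \eqref{eq:g} and Fatou's lemma show that $g_\lambda(\min\{w,j\})\uparrow g_\lambda(w)$ as $j\to\infty$. We may therefore assume that $w$ is bounded.

Let $\varphi$ solve the minimization problem in \eqref{eq:g} with $B_r$ in place of $B_1$, and let $e$ be the minimal value of the integral. Extending $\varphi$ by one shows that $e\geq g\lambda/2$. We have $0\leq\varphi\leq1$ and $\Delta\varphi=\frac\lambda2w\varphi$, so
\begin{equation}\label{eq:Green}
\int_{B_r}\Big(\nabla\varphi\cdot\nabla\chi+\frac\lambda2w\varphi\chi\Big)=\int_{\partial B_r}\chi\,\partial_n\varphi,\qquad\chi\in H^1(B_r).
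\end{equation}
The choices $\chi=\varphi$ and $\chi=1$ show that $\omega_1=\lambda w\varphi/(2e)$ and $\omega_2=\partial_n\varphi/e$ are probability densities on $B_r$ and $\partial B_r$. Choosing $\chi$ harmonic shows that $\omega_2$ is the $\omega_1$-average of the Poisson kernel. Since $\omega_1$ vanishes for $|x|>r/2$, the density $\omega_2$ is at most three times the uniform one.

For $\psi\in H^1(\Lambda)$, write $\psi_>=Q\psi$ and $\psi_<=\psi-\psi_>$, and set
$$
\psi_*=\int_{B_r}\psi_<\,\omega_1+\int_{\partial B_r}\psi_>\,\omega_2,\qquad
\mathcal E_0=\int_{B_r}\Big(|\nabla\psi_>|^2+\frac\lambda2w|\psi|^2\Big).
$$
By \eqref{eq:Green}, $e\psi_*=\int_{B_r}(\nabla\varphi\cdot\nabla\psi_>+\frac\lambda2w\varphi\psi)$. Hence $|\psi_*|^2\leq\mathcal E_0/e$. The Poincar\'e and trace inequalities, scaled to $B_r$, give
$$
\int U_r\Big|\psi_>-\int_{\partial B_r}\psi_>\,\omega_2\Big|^2\lesssim\int_{B_r}|\nabla\psi_>|^2 .
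$$
The oscillation of $\psi_<$ on $B_r$ is at most $2r\sup_{B_r}|\nabla\psi_<|$. Altogether,
\begin{equation}\label{eq:oneball}
\Big(\frac{g\lambda}2\int U_r|\psi|^2\Big)^{1/2}\leq(1+C\sqrt\lambda)\,\mathcal E_0^{1/2}+C\sqrt\lambda\,r\sup_{B_r}|\nabla\psi_<| .
\end{equation}
The same bound holds around each $y\in\mathcal Y$. Sobolev's inequality on the disjoint balls $B_{s/2}(y)$, together with $sK\leq1$, gives
$$
\sum_{y\in\mathcal Y}\sup_{B_r(y)}|\nabla\psi_<|^2\lesssim\sum_{j=0}^2s^{2j-2}\|\nabla^{j+1}\psi_<\|^2\lesssim s^{-2}K^2\|\psi\|^2 .
$$
Square \eqref{eq:oneball} using $(x+x')^2\leq(1+\kappa)x^2+2\kappa^{-1}x'^2$, and sum over $y$. Since $(1+\kappa)(1+C\sqrt\lambda)^2\leq(1-2\kappa)^{-1}$, the lemma follows.
\end{proof}

For each particle $i$, choose a set $\mathcal J_i$ of other particles with mutual distances at least $s$. The choice must be measurable and independent of $x_i$. Apply Lemma~\ref{lem:Dyson} in the variable $x_i$, multiply by $(1-\kappa)\lambda$, and sum over $i$. Since $w\geq0$, we obtain
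\begin{equation}\label{eq:many}
\bH_\lambda\geq\bH_0'+(1-3\kappa)\frac{g\lambda^2}2\sum_i\sum_{j\in\mathcal J_i}U_r(x_i-x_j)+\mathbb A-\frac{C\lambda^2}\kappa\Big(\frac{rK}s\Big)^2\cN,
\end{equation}
where $\bH_0'=\lambda\,\mathrm d\Gamma(h+(1-\kappa)\Delta Q)$. This operator commutes with $\bH_0$, and $\bH_0'\leq\bH_0$. If $\kappa\lambda K^2\geq1$, the product formula for $Z'=\tr e^{-\bH_0'}$ gives
\begin{equation}\label{eq:Zprime}
0\leq\log\frac{Z'}{Z_\free}\lesssim\sum_{|p|>K}e^{-\kappa\lambda|p|^2}\lesssim\frac{e^{-\kappa\lambda K^2/2}}{\kappa\lambda}.
\end{equation}

\subsection{Upper bound on the partition function}
We use \eqref{eq:many} twice, with different parameters. The first application removes the sectors with many particles.

\begin{lemma}\label{lem:number}
There is a constant $C_1$ such that, for every $k\geq0$,
\begin{equation}\label{eq:number}
\tr\big[(\lambda\cN)^k\one_{\{\lambda\cN>C_1L^2\}}e^{-\bH_\lambda}\big]\lesssim_ke^{-L^4}Z_\free .
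\end{equation}
\end{lemma}

\begin{proof}
Take $\kappa=1/4$, $K=L\lambda^{-1/2}$ and $s=2r$. For a small constant $b$, choose $r$ with $b/2\leq rK\leq b$ and $4\pi/r\in6\mathbb N$. Then \eqref{eq:param} holds, because $\eta>1/2$.

Tile $\Lambda$ by squares of side $r/2$, and color them with $36$ colors, with period six in each direction. For a given color, let $\mathcal J_i$ contain the least index $j\neq i$ from each square of that color that contains such a particle. These sets are $s$-separated. Average \eqref{eq:many} over the colors. Each particle that shares its square contributes at least $(36\pi r^2)^{-1}$ to the averaged double sum, and at most $Cr^{-2}$ particles are alone. Thus
$$
\bH_\lambda\geq\bH_0'+c\lambda^2r^{-2}(\cN-Cr^{-2})+\mathbb A-C\lambda^2K^2\cN,
$$
with $c,C$ independent of $b$. Since $\mathbb A\geq-CL\lambda\cN-CL^2$, a sufficiently small $b$ gives
\begin{equation}\label{eq:stable}
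\bH_\lambda\geq\bH_0'+L^2\lambda\cN-CL^4 .
\end{equation}
By \eqref{eq:Zprime}, $Z'\leq2Z_\free$. The min--max principle in each sector now proves \eqref{eq:number}.
\end{proof}

\begin{lemma}\label{lem:Zupper}
We have $Z_\lambda/Z_\free\leq z_{g,m}(1+C\lambda^c)$.
\end{lemma}

\begin{proof}
Decreasing $\eta$ if necessary, write $\eta=1/2+4a$ with $0<a\leq1/24$. Take
$$
r=2\lambda^\eta,\qquad s=K^{-1}=\lambda^{1/2+a},\qquad\kappa=\lambda^a .
$$
Let $\mathcal J_i$ consist of those $j\neq i$ for which $|x_j-x_l|\geq s$ whenever $l\neq i,j$. Set
$$
I=\frac{\lambda^2}2\sum_i\sum_{j\in\mathcal J_i}U_r(x_i-x_j),\qquad X=(1-3\kappa)gI+\mathbb A .
$$
Then \eqref{eq:many} reads $\bH_\lambda\geq\bH_0'+X-C\lambda^{3a}\lambda\cN$. Let $\Pi=\one_{\{\lambda\cN\leq C_1L^2\}}$. On the range of $\Pi$, we have $X\geq-CL^3$. Since $e^{-\bH_0'}-e^{-\bH_0}\geq0$, the Golden--Thompson inequality and \eqref{eq:upper} give
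\begin{equation}\label{eq:GT}
\tr[\Pi e^{-\bH_\lambda}]\leq e^{C\lambda^{3a}L^2}\Big(Z_\free\,\E[\Pi e^{-X}]+e^{CL^3}(Z'-Z_\free)\Big).
\end{equation}
The last term is $O(\lambda^\infty)Z_\free$ by \eqref{eq:Zprime}, since $\kappa\lambda K^2=\lambda^{-a}$.

The Mecke formula for the Poisson process gives
$$
\E[I\mid u]=\frac12\iint U_r(x-y)|u(x)|^2|u(y)|^2\exp\Big(-\frac1\lambda\int_{B_s(y)}|u|^2\Big)\dd x\dd y .
$$
On $\cG$, the exponent is $O(\lambda^{2a}L^6)$, and $r\|\nabla u\|_\infty\leq2\lambda^{4a}L^3$. Hence
$$
\E[X\mid u]\geq X_\lambda-C\lambda^aL^{18}\qquad\text{on }\cG .
$$

Next, $2\pi r^2\lambda^{-2}I$ counts the particles that have exactly one neighbor at distance less than $s$, that neighbor being at distance less than $r$. Adding a point $z$ can change the status of an old particle only if this particle lies in $B_s(z)$ and had at most one neighbor at distance less than $s$. A set of diameter less than $s$ contains at most two such particles. Their number is therefore bounded, and
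$$
|D_zX|\lesssim\lambda^2r^{-2}+\lambda L\lesssim\lambda^{2/3}.
$$
On $\cG$, the total intensity is $O(L^6/\lambda)$. Thus \eqref{eq:Wu} gives $\E[e^{-X}\mid u]\leq e^{-X_\lambda+C\lambda^c}$ there. Apply Lemma~\ref{lem:Nelson} with $X'=X_\lambda$, after replacing $X$ by $+\infty$ where $\Pi=0$. Together with \eqref{eq:GT} and \eqref{eq:number}, this proves the lemma.
\end{proof}

\subsection{A correlated trial state}

\begin{lemma}\label{lem:trial}
There is a state $\Gamma'$ with $\|\Gamma'-\tG_f\|_{\gS^1}=O(\lambda^\infty)$ and
$$
\cH(\Gamma',\Gamma_\lambda)\leq\log\frac{Z_\lambda}{Z_\free}-\log z_{g,m}+C\lambda^{1/4}L^2 .
$$
\end{lemma}

\begin{proof}
\textbf{Step 1: The correlation factor.}
Let $\varphi$ be the minimizer in \eqref{eq:g}, extended by one to $\Lambda$. It is even by uniqueness, and $0\leq\varphi\leq1$. Put $\varphi_1=\min\{1,\varphi/(1-\lambda^{1/4})\}$. For every $p<\infty$, Sobolev's inequality gives $\|1-\varphi\|_p\lesssim_p\|\nabla\varphi\|\lesssim\lambda^{1/2}$. The set $\Omega=\{\varphi_1<1\}$ therefore has measure $O(\lambda^\infty)$. Moreover,
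$$
\mathcal U:=\frac2\lambda|\nabla\varphi_1|^2+w\varphi_1^2\qquad\text{satisfies}\qquad\int\mathcal U\leq g(1+C\lambda^{1/4}).
$$
Define $\Theta=\min_{i<j}\varphi_1(x_i-x_j)$, with $\Theta=1$ if there are fewer than two particles. Almost everywhere, its gradient is that of a single pair. Hence
\begin{equation}\label{eq:Theta}
\lambda|\nabla\Theta|^2+\lambda^2\sum_{i<j}w(x_i-x_j)\Theta^2\leq\lambda^2\sum_{i<j}\mathcal U(x_i-x_j).
\end{equation}
Write $\tG=\tG_f$. Since $1-\Theta^2\leq\sum_{i<j}\one_\Omega(x_i-x_j)$ and $\E[f\int|u|^4]\lesssim L^2$,
$$
\theta:=\tr[(1-\Theta^2)\tG]\lesssim\lambda^{-2}L^2|\Omega|=O(\lambda^\infty).
$$
Set $\Gamma'=\Theta\tG\Theta/(1-\theta)$. Then $\|\Gamma'-\tG\|_{\gS^1}\lesssim\sqrt\theta$.

\smallskip\noindent\textbf{Step 2: Energy.}
By $\|f\|_{L^2}\lesssim1$,
\begin{equation}\label{eq:H2}
\tr[\bH_0^2\tG]=\E\big[f\big(\ip u{hu}^2+\lambda\|hu\|^2\big)\big]\leq\lambda^{-C},
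\end{equation}
and the same bound holds for $\mathbb A^2$. Apply the identity
$$
|\nabla(\Theta\xi)|^2=|\nabla\Theta|^2|\xi|^2+\re\nabla(\Theta^2\bar\xi)\cdot\nabla\xi
$$
in each sector. With \eqref{eq:Theta} and Young's inequality, it gives
$$
\ip{\Theta\xi}{\bH_\lambda\Theta\xi}\leq\re\ip{\Theta^2\xi}{(\bH_0+\mathbb A)\xi}+\frac12\int\mathcal U\int|u|^4 .
$$
Average with the weight $f$. By Cauchy--Schwarz and \eqref{eq:H2}, replacing $\Theta^2$ by one costs at most $\sqrt\theta\lambda^{-C}$. By \eqref{eq:Xl} and Lemma~\ref{lem:classical},
\begin{equation}\label{eq:energy}
\tr[\bH_\lambda\Theta\tG\Theta]\leq\tr[\bH_0\tG]+\E[fX_0]+C\lambda^{1/4}L^2 .
\end{equation}

\smallskip\noindent\textbf{Step 3: Entropy.}
For $\mathsf T\geq0$, let $S(\mathsf T)=-\tr\mathsf T\log\mathsf T$. Operator monotonicity of the logarithm gives $S(\mathsf T+\mathsf T')\leq S(\mathsf T)+S(\mathsf T')$. Take $\mathsf T=\tG^{1/2}(1-\Theta^2)\tG^{1/2}$, so that $0\leq\mathsf T\leq\tG$ and $\tr\mathsf T=\theta$. The operators $\tG-\mathsf T$ and $\Theta\tG\Theta$ have the same nonzero eigenvalues. Thus $S(\Theta\tG\Theta)\geq S(\tG)-S(\mathsf T)$. By the Gibbs variational principle,
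$$
S(\mathsf T)\leq\tr[\bH_0\mathsf T]+\theta\log\frac{Z_\free}\theta\leq\big(\theta\tr[\bH_0^2\tG]\big)^{1/2}+\theta\log\frac{Z_\free}\theta=O(\lambda^\infty),
$$
where we used $\log Z_\free\lesssim\lambda^{-1}$. Combining this with \eqref{eq:energy} and \eqref{eq:BL}, we find
$$
\tr[\bH_\lambda\Theta\tG\Theta]-S(\Theta\tG\Theta)\leq-\log Z_\free-\log z_{g,m}+C\lambda^{1/4}L^2 .
$$
Normalization changes this upper bound by $O(\lambda^\infty)$. Finally, $\tr[\bH_\lambda\Gamma']-S(\Gamma')=\cH(\Gamma',\Gamma_\lambda)-\log Z_\lambda$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:two}}
In the dilute case, Lemmas~\ref{lem:Zupper} and~\ref{lem:trial} give the free-energy bound and $\cH(\Gamma',\Gamma_\lambda)\lesssim\lambda^c$. Pinsker's inequality gives the trace-norm bound. The moment bound follows from \eqref{eq:number} and $Z_\lambda\gtrsim Z_\free$.

In the smooth case, $\lambda w_\varepsilon(0)\lesssim1$, so $|\alpha_\rmq|\lesssim L$ and $|\beta_\rmq|\lesssim L^2$. Keeping only the zero mode in \eqref{eq:square}, we obtain
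$$
W_\rmq\geq\frac1{2|\Lambda|}\big(\lambda\cN-|\Lambda|(\varrho+\alpha_\rmq)\big)^2-CL^2 .
$$
This implies \eqref{eq:stable} with $\bH_0$ in place of $\bH_0'$, and hence \eqref{eq:number}. On $\cG$, Lemma~\ref{lem:fluct} applies with $A=CL^{12}$ and $\gn\lesssim L^6$. It gives $\log\E[e^{-\Delta_\rmq}\mid u]\lesssim\lambda L^{24}$. By Lemma~\ref{lem:Nelson} with $X'=\E[W_\rmq\mid u]$, the right side of \eqref{eq:sandwich} is at most $\log z_{g,m}+C\lambda^c$. For $F=f$, the left side is $\cH(\tG_f,\Gamma_\lambda)+\log z_{g,m}+O(\lambda^c)$ by Lemma~\ref{lem:classical}. We conclude as in the dilute case.\qed

\section{Relative free energy in three dimensions}\label{sec:three}

We work under the assumptions of Theorem~\ref{thm:three}, with $w=w_\varepsilon$. Note that $\varepsilon^{-1}\ll\lambda^{-1/4}$. The elementary bounds $|\alpha_\diamond|\lesssim\varepsilon^{-1}$ and $\int wG^2\lesssim\varepsilon^{-2}$ are recorded in the proof of \cite[Theorem~2.4]{Lia26}. Define
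$$
\cW[u]=\tfrac12\ip M{\sw M}-\alpha_\rmc\ip1M,\qquad z_*=\E e^{-\cW},\qquad f=\frac{e^{-\cW}}{z_*},\qquad F_\diamond=\frac{e^{s_\diamond-W_\diamond}}{z_*}.
$$
Jensen's inequality gives $z_*\geq e^{-C\varepsilon^{-2}}$. Moreover, $0\leq s_\diamond\lesssim\varepsilon^{-2}$, and all three interactions are at least $-C\varepsilon^{-2}$. Hence
\begin{equation}\label{eq:Linfty}
f+F_\rmq+F_\rmc\leq e^{C\varepsilon^{-2}}.
\end{equation}

\subsection{A priori bounds}
Put $T=\|\sw^{1/2}M\|$ and $\sK_2=\lambda w(0)/2-\sK_1\geq0$. For a large constant $C_*$, let
$$
\cG_1=\big\{T\leq C_*\varepsilon^{-1}\big\}\cap\bigcap_{j=1,2}\big\{\wick{\ip u{\sK_ju}}\geq-C_*\lambda\varepsilon^{-4}\big\}.
$$

\begin{lemma}\label{lem:G1}
If $C_*$ is large enough, then $\E[(f+F_\rmq+F_\rmc)\one_{\cG_1^c}]=O(\lambda^\infty)$. On $\cG_1$, for $t\in\{1,2\}$,
\begin{equation}\label{eq:G1}
\E[W_\diamond\mid u]=\cW+s_\diamond+O(\delta),\qquad0\leq\log\E[e^{-t\Delta_\diamond}\mid u]\lesssim\lambda\varepsilon^{-2}\gn .
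\end{equation}
\end{lemma}

\begin{proof}
Choose a real unit vector $\phi$ with $\ip\phi{y_\diamond}=\|y_\diamond\|\geq T-C\varepsilon^{-1}$. By \eqref{eq:square},
$$
W_\diamond\geq\varepsilon^{-1}\ip\phi{y_\diamond+Y_\diamond}-C\varepsilon^{-2}.
$$
By \eqref{eq:n}, $\|\sB_\diamond\|\lesssim\lambda(\varrho+\varepsilon^{-3/2}T)$. Since $\lambda\varepsilon^{-5/2}\to0$, Lemma~\ref{lem:mgf} applies to $-\varepsilon^{-1}\sw^{1/2}\phi$ and gives
$$
\E[F_\diamond\mid u]\leq\exp\big(C\varepsilon^{-2}-T/(2\varepsilon)\big).
$$
The same bound holds for $f$. This controls the event $T>C_*\varepsilon^{-1}$.

Let $b_l\geq0$ be the eigenvalues of $\sC_\lambda^{1/2}\sK_j\sC_\lambda^{1/2}$. They satisfy $\sum b_l^2\lesssim\lambda^2\varepsilon^{-6}$. For $t\geq0$,
$$
\E\exp\big(-t\,\wick{\ip u{\sK_ju}}\big)=\prod_l\frac{e^{tb_l}}{1+tb_l}\leq e^{Ct^2\lambda^2\varepsilon^{-6}}.
$$
Each of the other two conditions therefore fails with probability at most $\exp(-cC_*^2\varepsilon^{-2})$. With \eqref{eq:Linfty}, this proves the first claim.

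On $\cG_1$, we have $|\ip1M|\lesssim T\lesssim\varepsilon^{-1}$. The two centered quadratic forms sum to $\frac\lambda2w(0)\ip1M=O(\lambda\varepsilon^{-4})$. Their lower bounds then show that each of them is $O(\lambda\varepsilon^{-4})$. The formula for $\E[W_\diamond\mid u]$ follows from \eqref{eq:traces} and \eqref{eq:ct3}. Finally, apply Lemma~\ref{lem:fluct} with $A=C\varepsilon^{-2}$, and use $\lambda\varepsilon^{-5}\lesssim\varrho\leq\gn$.
\end{proof}

\subsection{A local density bound}
Write $\rho=w*|u|^2$. On $\cG_1$, we know so far that
\begin{equation}\label{eq:crude}
\gn+\|\rho\|_\infty\lesssim\varrho+\varepsilon^{-5/2}\lesssim\lambda^{-5/8}.
\end{equation}
Inserted in \eqref{eq:G1}, this would require $\eta<2/9$. The following estimate shows that $\gn$ is essentially of order $\varrho$.

\begin{lemma}\label{lem:local}
For $t\geq0$, we have $\E[f\one_{\cG_1}\one_{\{\gn>t\varrho\}}]\lesssim\varepsilon^{-3}e^{-ct}$.
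\end{lemma}

\begin{proof}
\textbf{Step 1: Local norms.}
Fix $b>0$ such that $v\geq v(0)/2$ on $B_{3b}$, and let $\ell=b\varepsilon$. Let $[\psi]_{p,x}$ be the $L^p$ norm for normalized Lebesgue measure on $B_\ell(x)$, and put $[\psi]_p=\sup_x[\psi]_{p,x}$. We claim that
\begin{equation}\label{eq:localnorms}
\rho\gtrsim[u]_{2,x}^2\ \text{ on }B_{2\ell}(x),\qquad[\rho]_{5/2}\lesssim[u]_2^2,\qquad\gn\lesssim\varrho+[u]_2^2 .
\end{equation}
The first bound follows from the choice of $b$. For the second, $(1-\Delta)\widehat v\in L^{5/3}$, so $(1+|x|^2)v\in L^{5/2}$ by Hausdorff--Young. By H\"older's inequality, the $L^{5/2}$ norms of $v$ on the unit lattice cubes are summable. Split $v$ over these cubes and apply Young's inequality to each piece. For the third bound, $\sw\lesssim(1-\varepsilon^2\Delta)^{-(3+\delta_0)/2}$ as operators. The kernel of the latter is the periodization of a positive function bounded by $C\varepsilon^{-3}e^{-c|x|/\varepsilon}$, and Schur's test applies.

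\smallskip\noindent\textbf{Step 2: A maximum principle.}
Let $V=\rho-\varrho-\alpha_\rmc$ and $\mathsf R=(\sC_\lambda^{-1}+\varrho)^{-1}$. Decompose
$$
u=u^\flat+u^\sharp,\qquad u^\flat=\mathsf R\big((\varrho-V)u\big).
$$
Then $(\sC_\lambda^{-1}+V)u^\flat=(\varrho-V)u^\sharp$, or equivalently
\begin{equation}\label{eq:fixed}
u^\flat=e^{-\lambda h}\big[(1-\lambda V)u^\flat+\lambda(\varrho-V)u^\sharp\big].
\end{equation}
We show that
\begin{equation}\label{eq:max}
\gn\lesssim\varrho+[u^\sharp]_{10}^2\qquad\text{on }\cG_1 .
\end{equation}
Choose $x$ at which $N:=[u^\flat]_2$ is attained. By \eqref{eq:localnorms}, we may assume that $N\geq2[u^\sharp]_{10}$ and that $N^2/\varrho$ exceeds a large constant. Then $N/2\leq[u]_{2,x}\leq[u]_2\leq2N$. Since $|\alpha_\rmc|\leq\varrho$, it follows that
$$
V\geq cN^2\ \text{ on }B_{2\ell}(x),\qquad[\varrho-V]_{5/2}\lesssim N^2 .
$$
By \eqref{eq:crude}, $0\leq1-\lambda V\leq2$ everywhere. The kernel of $e^{-\lambda h}$ is nonnegative and has mass at most one. Its mass outside $B_\ell$ is at most $Ce^{-c\ell^2/\lambda}\leq\lambda$. Taking $[\,\cdot\,]_{2,x}$ in \eqref{eq:fixed}, and using the Minkowski and H\"older inequalities, we obtain
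$$
N\leq(1-c\lambda N^2)N+2\lambda N+C\lambda N^2[u^\sharp]_{10}.
$$
Since $N$ is large, $N\lesssim[u^\sharp]_{10}$. This proves \eqref{eq:max}.

\smallskip\noindent\textbf{Step 3: The tail of $u^\sharp$.}
For $x\in\Lambda$ and complex $|z|\leq1$, put $\psi=z\mathsf R\delta_x$. From $\mathsf R\leq\sC_\lambda$ and $\mathsf R\leq(h+\varrho)^{-1}$, we get
$$
\ip\psi{\sC_\lambda^{-1}\psi}\leq\varrho|z|^2,\qquad\|\psi\|^2\lesssim\lambda^{1/4}|z|^2 .
$$
Moreover, $\ip{\sC_\lambda^{-1}\psi}u+\ip\psi{Vu}=\bar z\,u^\sharp(x)$. The Cameron--Martin formula for the shift $u\mapsto u+\psi$ in $z_*$ therefore reads
$$
\E\big[f\exp\big(-2\re(\bar z\,u^\sharp(x))-\mathcal Q\big)\big]=1,
$$
where
\begin{align*}
\mathcal Q&=\ip\psi{\sC_\lambda^{-1}\psi}+\ip V{|\psi|^2}+\tfrac12\big\|\sw^{1/2}\big(2\re(\bar\psi u)+|\psi|^2\big)\big\|^2\\
&\leq\varrho|z|^2+5\|\rho\|_\infty\|\psi\|^2+w(0)\|\psi\|^4 .
\end{align*}
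On $\cG_1$, \eqref{eq:crude} gives $\mathcal Q\lesssim\varrho|z|^2$. Taking $z=\pm\theta,\pm i\theta$, we deduce that
$$
\E\big[f\one_{\cG_1}e^{\theta|u^\sharp(x)|}\big]\leq4e^{C\varrho\theta^2},\qquad0\leq\theta\leq1 .
$$
The function $y\mapsto\max\{e^9,\exp(y^{1/10})\}$ is convex on $[0,\infty)$. By Jensen's inequality, $\exp(\theta[u^\sharp]_{10})\leq e^9+|B_\ell|^{-1}\int_\Lambda e^{\theta|u^\sharp|}$. For $t$ above a fixed constant, \eqref{eq:max} and Markov's inequality now give
$$
\E[f\one_{\cG_1}\one_{\{\gn>t\varrho\}}]\lesssim\varepsilon^{-3}\exp\big(C\varrho\theta^2-c\theta\sqrt{t\varrho}\big).
$$
By \eqref{eq:crude}, the event is empty if $t>\varrho$. Otherwise, take $\theta$ to be a small multiple of $\sqrt{t/\varrho}$. For bounded $t$, the claim is trivial.
\end{proof}

\subsection{Comparison of the partition functions}
Let $\cG_2=\cG_1\cap\{\gn\leq L^2\varrho\}$. On $\cG_1$, \eqref{eq:G1} gives $\E[F_\diamond\mid u]\lesssim f\exp(C\lambda\varepsilon^{-2}\gn)$. Since $\lambda\varepsilon^{-2}\varrho\to0$, Lemmas~\ref{lem:G1} and~\ref{lem:local} imply
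\begin{equation}\label{eq:bad}
\E[(f+F_\rmq+F_\rmc)\one_{\cG_2^c}]=O(\lambda^\infty).
\end{equation}
On $\cG_2$, for $t\in\{1,2\}$,
\begin{equation}\label{eq:good}
F_\diamond=fe^{-\Delta_\diamond+O(\delta)},\qquad1\leq\E[e^{-t\Delta_\diamond}\mid u]\leq1+C\delta .
\end{equation}
Thus $\E F_\diamond=1+O(\delta)$, that is,
\begin{equation}\label{eq:logs}
\log\E e^{-W_\diamond}=\log z_*-s_\diamond+O(\delta).
\end{equation}
Use the trial weight $f_*=f\one_{\cG_2}/\E[f\one_{\cG_2}]$ in \eqref{eq:sandwich}. By \eqref{eq:G1} and \eqref{eq:bad},
$$
-\E[f_*(\log f_*+W_\rmq)]=\log z_*-s_\rmq+O(\delta).
$$
Consequently,
\begin{equation}\label{eq:entropy3}
\cH(\tG_{f_*},\Gamma_\lambda)+\Big|\log\E e^{-W_\rmq}-\log\frac{Z_\lambda}{Z_\free}\Big|\lesssim\delta .
\end{equation}
Since $z_\varepsilon=\E e^{-W_\rmc}$, \eqref{eq:logs} and \eqref{eq:entropy3} prove the first bound in \eqref{eq:main3}.

\section{Convergence of reduced density matrices}\label{sec:rdm}

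We use two estimates from \cite[Lemmas~6.5 and~6.6]{Lia26}. For $1<p\leq\infty$ with conjugate exponent $p'$,
\begin{equation}\label{eq:weighted}
\|\gamma_F^{(k)}[u]\|_{\gS^2}+\|\gamma_F^{(k)}[\Phi]\|_{\gS^2}\lesssim_k(p')^k\|F\|_{L^p}.
\end{equation}
If, in addition, $F\geq0$ depends only on $u$, then, with $\gamma_F^{(0)}=\E F$,
\begin{equation}\label{eq:add}
\gamma_F^{(k)}[u]\leq\gamma_F^{(k)}[\Phi],\qquad
\|\gamma_F^{(k)}[\Phi]-\gamma_F^{(k)}[u]\|_{\gS^2}\lesssim_k\sum_{j=1}^k\|\gamma_F^{(k-j)}[u]\|_{\gS^2}\|\sD\|_{\gS^2}^j .
\end{equation}

\subsection{Two dimensions}

\begin{proof}[Proof of Theorem~\ref{thm:dilute}, and of Theorem~\ref{thm:all} for $\eta\leq1/2$]
The free-energy bound is contained in Proposition~\ref{prop:two}. Let $f$ be as in Section~\ref{sec:two}, and let $\tG=\tG_f$. We have $\tr[(\lambda\cN)^k\tG]\lesssim_k\E[f(1+\|u\|^{2k})]\lesssim_kL^k$. By Cauchy--Schwarz and Proposition~\ref{prop:two},
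\begin{align*}
k!\lambda^k\|\Gamma_\lambda^{(k)}-\tG^{(k)}\|_{\gS^1}&\leq\sum_n(\lambda n)^k\|\Gamma_{\lambda,n}-\tG_n\|_{\gS^1}\\
&\leq\|\Gamma_\lambda-\tG\|_{\gS^1}^{1/2}\big(\tr[(\lambda\cN)^{2k}(\Gamma_\lambda+\tG)]\big)^{1/2}\lesssim_k\lambda^{c/2}L^{2k}.
\end{align*}
With $\bar f=\E[f\mid u]$, we have $k!\lambda^k\tG^{(k)}=\gamma_{\bar f}^{(k)}[u]$. By \eqref{eq:weighted}, \eqref{eq:add} and \eqref{eq:D}, this differs from $\gamma_{\bar f}^{(k)}[\Phi]$ by $O(\lambda^{1/2})$ in $\gS^2$. By \eqref{eq:weighted} and Lemma~\ref{lem:classical}, the latter differs from $\gamma_f^{(k)}[\Phi]=\gamma_{\nu_{g,m}}^{(k)}$ by $O(\lambda^{1/4})$.
\end{proof}

\subsection{Three dimensions}
We return to the notation of Section~\ref{sec:three} and put $f_\diamond=F_\diamond/\E F_\diamond$, so that $\gamma_{f_\rmc}^{(k)}[\Phi]=\gamma_{\nu_\varepsilon}^{(k)}$. Three further results are needed. The kernel domination bound \cite[Proposition~7.1]{Lia26} holds for every $\lambda>0$ and states that
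\begin{equation}\label{eq:kernel}
k!\lambda^k\|\Gamma_\lambda^{(k)}\|_{\gS^2}\leq e^{k\lambda(\varrho+|\alpha_\rmq|)}\frac{Z_\free\,\E e^{-W_\rmq}}{Z_\lambda}\|\gamma_{f_\rmq}^{(k)}[u]\|_{\gS^2}.
\end{equation}
The classical results \cite[Proposition~C.2 and Corollary~2.5]{Lia26}, which rest on \cite{NZZ25}, state that
\begin{equation}\label{eq:NZZ}
\sup_{0<\varepsilon\leq1}\|\gamma_{\nu_\varepsilon}^{(k)}\|_{\gS^2}<\infty,\qquad\lim_{\varepsilon\to0}\big\|\gamma_{\nu_\varepsilon}^{(k)}-\gamma^{(k)}_{\nu_{\Phi^4_3}}\big\|_{\gS^2}=0 .
\end{equation}
Finally, by \cite[Lemma~11.4]{LNR21}, states commuting with $\cN$ satisfy
\begin{equation}\label{eq:LNR}
\|\Gamma^{(k)}-\tG^{(k)}\|_{\gS^2}^2\lesssim_k\|\Gamma-\tG\|_{\gS^1}\sum_{j=k}^{2k}\big(\|\Gamma^{(j)}\|_{\gS^2}+\|\tG^{(j)}\|_{\gS^2}\big).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
The free-energy bound was proved in Section~\ref{sec:three}, and \eqref{eq:zeta} is proved in Appendix~\ref{app}.

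\smallskip\noindent\textbf{Step 1: A priori bounds.}
Call a weight $F$ \emph{negligible} if $0\leq F\leq e^{C\varepsilon^{-2}}$ and $\E F=O(\lambda^\infty)$. Take $p'=2\varepsilon^{-2}$ in \eqref{eq:weighted}, and use $\|F\|_{L^p}\leq\|F\|_{L^1}^{1/p}\|F\|_{L^\infty}^{1/p'}$. This shows that the fixed-order correlations of a negligible weight are $O(\lambda^\infty)$ in $\gS^2$.

On $\cG_2$, \eqref{eq:good} gives $\E[e^{-\Delta_\rmc}-1+\Delta_\rmc\mid u]\lesssim\delta$. Since $e^{-x}-1+x\gtrsim\min\{x^2,|x|\}$, we get $\E[|\Delta_\rmc|\mid u]\lesssim\sqrt\delta$. Given $u$, the variable $\Delta_\rmc$ is a Gaussian polynomial of degree at most four. By \eqref{eq:chaos}, $\PP(\Delta_\rmc>1\mid u)=O(\lambda^\infty)$ uniformly on $\cG_2$. Again by \eqref{eq:good},
$$
f_*\leq Cf_\rmc+f_*\one_{\{\Delta_\rmc>1\}},\qquad\E[f_\rmq\mid u]\leq Cf_*+\E[f_\rmq\mid u]\one_{\cG_2^c}.
$$
The last term in each inequality is negligible, by the preceding bound, \eqref{eq:Linfty} and \eqref{eq:bad}. The first inequality and \eqref{eq:NZZ} bound $\gamma_{f_*}^{(k)}[\Phi]$, and \eqref{eq:add} then bounds $\gamma_{f_*}^{(k)}[u]$. The second inequality bounds $\gamma_{f_\rmq}^{(k)}[u]$. With \eqref{eq:kernel} and \eqref{eq:entropy3}, we conclude that
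\begin{equation}\label{eq:apriori}
\|\gamma_{f_*}^{(k)}[\Phi]\|_{\gS^2}+\|\gamma_{f_*}^{(k)}[u]\|_{\gS^2}+\lambda^k\|\Gamma_\lambda^{(k)}\|_{\gS^2}\lesssim_k1,\qquad k\geq1 .
\end{equation}

\smallskip\noindent\textbf{Step 2: The three comparisons.}
Pinsker's inequality, \eqref{eq:entropy3}, \eqref{eq:LNR} and \eqref{eq:apriori} give
$$
\|k!\lambda^k\Gamma_\lambda^{(k)}-\gamma_{f_*}^{(k)}[u]\|_{\gS^2}\lesssim_k\delta^{1/4}.
$$
By \eqref{eq:add} and \eqref{eq:D}, replacing $u$ by $\Phi$ costs $O(\lambda^{1/4})$. Finally, \eqref{eq:good} gives $\E[(e^{-\Delta_\rmc}-1)^2\mid u]\lesssim\delta$ on $\cG_2$. Together with \eqref{eq:bad}, this yields $\|f_*-f_\rmc\|_{L^1}\lesssim\sqrt\delta$.

Let $P$ be a finite Fourier projection. For a real weight $F$ and two independent copies of $(F,\Phi)$,
$$
\|\gamma_F^{(k)}[P\Phi]\|_{\gS^2}^2=\E\big[F_1F_2|\ip{P\Phi_1}{P\Phi_2}|^{2k}\big].
$$
As in \cite[Lemma~6.4]{Lia26}, we apply Cauchy--Schwarz and remove $P$ to obtain
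$$
\|\gamma_{f_*-f_\rmc}^{(k)}[\Phi]\|_{\gS^2}^2\leq\|f_*-f_\rmc\|_{L^1}\|\gamma_{f_*+f_\rmc}^{(2k)}[\Phi]\|_{\gS^2}\lesssim_k\sqrt\delta .
$$
Adding the three errors proves the second bound in \eqref{eq:main3}.
\end{proof}

\section{Derivation of the local $\Phi^4_d$ measures}\label{sec:local}

\begin{lemma}\label{lem:g}
Under Assumption~\ref{ass:smooth}, uniformly for small $\varepsilon$,
$$
g_\lambda(w_\varepsilon)^{-1}=1+\frac\lambda{4\pi}\log\frac1\varepsilon+O(\lambda).
$$
\end{lemma}

\begin{proof}
Let $e=\lambda g_\lambda(w_\varepsilon)/2$, and suppose that $v$ is supported in $B_R$. In \eqref{eq:g}, use a trial function that is constant on $B_{R\varepsilon}$ and harmonic outside. Optimizing the constant gives $e^{-1}\geq2/\lambda+(2\pi)^{-1}\log(1/(R\varepsilon))$. Conversely, for the minimizer $\varphi$, Cauchy--Schwarz gives
$$
1=\int w_\varepsilon\varphi+\int w_\varepsilon(1-\varphi)\leq e^{1/2}\Big(\frac2\lambda+\ip{w_\varepsilon}{(-\Delta_{B_1})^{-1}w_\varepsilon}\Big)^{1/2}.
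$$
Here $\Delta_{B_1}$ is the Dirichlet Laplacian, and the inner product is $(2\pi)^{-1}\log(1/\varepsilon)+O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all} for $\eta>1/2$]
Put $\tau=\int w_\varepsilon G_\lambda$ and $E=\int w_\varepsilon G_\lambda^2$. Expanding \eqref{eq:W} with the counterterms \eqref{eq:ct2} gives
$$
W_\rmq=\lambda^2\sum_{i<j}w_\varepsilon(x_i-x_j)-(\varrho+\tau)\lambda\cN+\frac{|\Lambda|}2(\varrho^2+2\varrho\tau-E).
$$
Since $|G_\lambda(x)-\varrho|\lesssim|x|^2/\lambda$, we have $\tau=\varrho+O(\lambda^c)$ and $E=\varrho^2+O(\lambda^c)$. By Lemma~\ref{lem:g}, $g=g_\lambda(w_\varepsilon)=1+O(\lambda L)$. Up to an additive constant $O(\lambda^c)$, the operator $\bH_0+W_\rmq$ is therefore the Hamiltonian \eqref{eq:H} with $m=(2g-1)\varrho-\tau=O(\lambda^c)$. Assumption~\ref{ass:dilute} holds with any exponent in $(1/2,\eta)$, so Theorem~\ref{thm:dilute} applies. By the Lipschitz bound in Lemma~\ref{lem:classical} and \eqref{eq:weighted}, replacing $(g,m)$ by $(1,0)$ in \eqref{eq:main2} costs $O(\lambda^c)$.
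\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:exp} and~\ref{cor:three}]
For hard discs of diameter $\mathfrak a$, the minimizer in \eqref{eq:g} is $\log_+(|x|/\mathfrak a)/\log(1/\mathfrak a)$. The stated diameter thus gives $g_\lambda(w)=g_*$. For $\varepsilon=e^{-t/\lambda}$, Lemma~\ref{lem:g} gives $g_\lambda(w_\varepsilon)=(1+t/4\pi)^{-1}+O(\lambda)$. Theorem~\ref{thm:dilute} and the same Lipschitz bound prove Corollary~\ref{cor:exp}. Corollary~\ref{cor:three} follows from \eqref{eq:main3} and \eqref{eq:NZZ}.
\end{proof}

\appendix

\section{The free-energy correction in three dimensions}\label{app}

We prove \eqref{eq:zeta}. Let $c_0$, $c_\lambda$ and $\widehat D$ be the symbols of $\sC_0$, $\sC_\lambda$ and $\sD$, regarded as functions on $\R^3$. Since $G^2-G_\lambda^2=(G+G_\lambda)D$,
$$
s_\rmc-s_\rmq=\frac1{2|\Lambda|}\sum_k\widehat v(\varepsilon k)J(k),\qquad
J(k)=\sum_p\big[(c_0+c_\lambda)(p)\widehat D(p+k)-\lambda c_\lambda(p)\big].
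$$
Put $\chi(t)=t^{-2}-e^t(e^t-1)^{-2}$, so that $0<\chi(t)\lesssim(1+t)^{-2}$. Then $J(0)=\lambda^2\sum_p\chi(\lambda h(p))$, and convergence of Riemann sums gives
$$
\lambda^{-1/2}J(0)\longrightarrow2\pi\int_0^\infty t^{1/2}\chi(t)\dd t=-\pi^{3/2}\zeta(1/2)>0 .
$$
Here we used $\int_0^\infty t^{z-1}\chi(t)\dd t=-\Gamma(z)\zeta(z-1)$ for $0<z<2$. This follows by analytic continuation from the Mellin transform of $e^t(e^t-1)^{-2}$.

Next, $\widehat D(p)+\lambda^{-1/2}|\nabla\widehat D(p)|\lesssim\lambda(1+\lambda|p|^2)^{-1}$. We also have
$$
\sup_{y\in\R^3}\sum_p\frac1{h(p)(1+\lambda|p+y|^2)}\lesssim\lambda^{-1/2},
$$
by direct summation over $|p|\leq\lambda^{-1/2}$ and Cauchy--Schwarz over the remaining momenta. Therefore
$$
|J(k)-J(0)|\lesssim\lambda^{1/2}\min\{1,\lambda^{1/2}|k|\}.
$$
Since $\lambda^{1/2}/\varepsilon\to0$, the decay of $\widehat v$ allows us to replace $J(k)$ by $J(0)$, with an error $o(\lambda^{1/2}\varepsilon^{-3})$. Finally, $\varepsilon^3|\Lambda|^{-1}\sum_k\widehat v(\varepsilon k)\to v(0)$, which proves \eqref{eq:zeta}.

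\end{document}
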